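\documentclass[12pt]{article}

\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\def\remark{{\medskip\noindent \bf Remark:\hspace{0.5em}}}

\def\Rst{{\mathbb R}}
\def\Zst{{\mathbb Z}}
\def\oh{{\tfrac{1}{2}}}
\def\ft{{\tfrac{4}{3}}}

\begin{document}

\title{Unimodal mixtures of Gaussians yield Gabor frames}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that $(g,a,b)$ is a Gabor frame if and only if $ab<1$ whenever $g$
or $\hat g$ is an integrable scale mixture of Gaussians with a finite
unimodal mixing measure. This covers the Gaussian, the hyperbolic secant and
all other even totally positive windows. It also covers many windows for
which neither $g$ nor $\hat g$ is totally positive. Among the examples are
$\exp(-|t|^{\alpha})$ for $0<\alpha\le 2$, the symmetric stable densities,
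the Student and Mat\'ern windows, and all even integrable bell-shaped
functions. The proof replaces the Ron-Shen inequality by a sufficient
condition that is linear in the window. The same condition handles Janssen's
superconvex windows, and it determines the frame sets of the continuous,
compactly supported windows $(1-|t|)_+^{\alpha}$, $\alpha\ge2$.
\end{abstract}

\noindent
{\em AMS Subject Classification:} 42C15, 42A82, 94A12.

\noindent
{\em Key words:} Gabor frame, frame set, Gaussian mixture, unimodality,
bell-shaped function, superconvex window.

\section{Introduction and results}
\label{s:1}

Let $g\in L^2(\Rst)$ and $a,b>0$, and write
$g_{x,y}(t)=e^{2\pi iyt}g(t-x)$. The triple $(g,a,b)$ is called a Gabor
frame if, for some $0<A\le B<\infty$,
\begin{equation}
A\|f\|^2\le\sum_{n,m\in\Zst}|\langle f,g_{na,mb}\rangle|^2\le B\|f\|^2,
\qquad f\in L^2(\Rst).
\label{frame}
\end{equation}
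The pairs $(a,b)$ for which this holds form the frame set of $g$. We put
$\hat g(\nu)=\int g(t)e^{-2\pi i\nu t}dt$, and we use \cite{Gro01} for the
general theory.

The windows in our results are even, continuous, integrable and
non-increasing on $[0,\infty)$. They belong to the Wiener space, so the upper
bound in \eqref{frame} always holds. The lower bound fails for $ab>1$ by the
density theorem. It also fails for $ab=1$, since the Zak transform is then
continuous and has a zero; see \cite{Gro01}, Chs.~6--8. The basic question is
which windows give a frame for all $ab<1$.

Daubechies \cite{Dau90} conjectured that positivity of $g$ and $\hat g$ is
enough, and Janssen \cite{Jan96} disproved this. Frames for all $ab<1$ were
obtained for the Gaussian by Lyubarskii \cite{Lyu92} and Seip and Wallst\'en
\cite{SW92}, for the hyperbolic secant by Janssen and Strohmer \cite{JS02},
and for the two-sided exponential by Janssen \cite{Jan03a}. These three
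windows are totally positive. After the partial results in
\cite{GS13,GRS18,Gro23}, all continuous integrable totally positive windows
were recently settled by de Dios Pont, Gr\"ochenig, Liehr, Shafkulovska and
Taylor \cite{DGLST26}. Frame sets are also known for certain rational windows
\cite{BKL23}, complex secants \cite{BB23}, one-sided windows \cite{BK26},
indicator functions of intervals \cite{DS16}, and the first Hermite function
\cite{FP26}. As far as we know, however, the published positive answers in
Daubechies' setting all concern windows for which $g$ or $\hat g$ is totally
positive. This is a rigid property, which is in general destroyed by taking
sums. It excludes such simple windows as $\exp(-|t|^{3/2})$ and
$(1+t^2)^{-3/2}$.

In this paper we prove Daubechies' assertion for a large class of mixtures
\begin{equation}
g(t)=\int_{(0,\infty)}e^{-\pi\gamma t^2}\,d\mu(\gamma),\qquad
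0<\int_{(0,\infty)}(1+\gamma^{-1/2})\,d\mu(\gamma)<\infty,
\label{mix}
\end{equation}
where $\mu$ is a positive measure. Both $g$ and $\hat g$ are then positive,
continuous and integrable.

\begin{theorem}
\label{main}
Let $g$ be as in \eqref{mix}. Assume that there is a $\gamma_0\in[0,\infty]$
such that, apart from a possible atom at $\gamma_0$, the measure $\mu$ has a
density $w$ with
\begin{equation}
\begin{aligned}
&\gamma^{3/2}w(\gamma)\ \text{non-decreasing on }(0,\gamma_0),\\
&w(\gamma)\ \text{non-increasing on }(\gamma_0,\infty).
\end{aligned}
\label{uni}
\end{equation}
Then $(g,a,b)$ is a Gabor frame if and only if $ab<1$.
\end{theorem}

Every unimodal $\mu$ satisfies \eqref{uni}. The factor $\gamma^{3/2}$ makes
the class invariant under the Fourier transform. Recall that a smooth
function $g\ge0$ is bell-shaped if it tends to zero at $\pm\infty$ and
$g^{(n)}$ changes sign exactly $n$ times for every $n$.

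\begin{corollary}
\label{cor}
The following windows and their Fourier transforms have the frame set
$\{ab<1\}$:
\begin{itemize}
\item[(a)] $\exp(-|t|^\alpha)$ with $0<\alpha\le2$, $(1+t^2)^{-\alpha}$ with
$\alpha>\oh$, $(\cosh t)^{-\alpha}$ with $\alpha>0$, and all finite products
of dilates of these functions;
\item[(b)] all even integrable totally positive functions;
\item[(c)] all even integrable bell-shaped functions.
\end{itemize}
\end{corollary}

The Fourier transforms of the first two families in (a) are the symmetric
stable densities and the Mat\'ern windows. Part (b) is contained in
\cite{DGLST26}; it is listed to show that the classical even examples belong
to the class. None of the frame sets quoted above is used in our proofs, not
even that of the Gaussian.

Our second result concerns windows that need not be Gaussian mixtures.

\begin{theorem}
\label{super}
Let $b>0$, and let $g\ne0$ be an even function such that
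\begin{equation}
g(t)=s(t)+s(t+1/b),\qquad t\ge0,
\label{sc}
\end{equation}
with $s$ continuous, non-negative, convex and integrable on $[0,\infty)$.
Then $(g,a,b)$ is a Gabor frame if and only if $ab<1$ and $g(a/2)>0$.

The hypothesis holds for every $b>0$ if $g\neq0$ is even, continuous and
integrable, and $-g'$ exists and is non-negative and convex on $(0,\infty)$.
\end{theorem}

Windows \eqref{sc} with strictly convex $s$ were introduced by Janssen
\cite{Jan03b}, who called them superconvex and obtained frames for
$1/ab=2,3,\ldots$\,. By Theorem~\ref{super}, the frame set of
$(1-|t|)_+^\alpha$, $\alpha\ge2$, is $\{ab<1,\ a<2\}$. We know of no
continuous compactly supported window whose frame set has been determined in
the literature.

Theorem~\ref{main} is obtained by (i) bounding the Ron-Shen sum from below in
terms of a quadratic form $Q_g$ that depends linearly on $g$, (ii) proving
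that $Q_g$ is positive definite for the windows
\begin{equation}
\varphi_\gamma(t)=e^{-\pi\gamma t^2},\ \ \gamma\ge1,\qquad
\psi_T(t)=\int_1^T v^{-1/2}e^{-\pi t^2/v}\,dv,\ \ T>1,
\label{blocks}
\end{equation}
and (iii) observing that, after the appropriate dilation, either $g$ or
$\hat g$ is a positive superposition of these windows. The form $Q_g$ is
built from piecewise linear interpolation, a familiar tool in irregular
sampling, cf.~\cite{AF98}. Passing from Gaussians to their mixtures through a
linear inequality is also known from other problems, see for instance
\cite{CLV13}.

Section~\ref{s:2} contains steps (i) and (iii), and Section~\ref{s:3}
contains step (ii). Theorem~\ref{super} is proved in Section~\ref{s:4}, and
Corollary~\ref{cor} in Section~\ref{s:5}.

\section{Proof of the main result}
\label{s:2}

As in \cite{JS02}, we start from the time-domain criterion of Ron and Shen
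\cite{RS97}. Throughout, $c=(c_l)_{l\in\Zst}$ is a real, finitely supported
sequence with $\ell^2$-norm $\|c\|$, and
\begin{equation}
f(t)=\sum_l c_l\,g(t-l)
\label{f}
\end{equation}
for the real window $g$ under consideration. By the criterion, $A$ is a lower
frame bound for $(g,a,1)$ provided that
\begin{equation}
\sum_{x\in\Lambda}f(x)^2\ge A\|c\|^2
\label{RS}
\end{equation}
for all $c$ and all translates $\Lambda$ of $a\Zst$.

Let $\oh\le a<1$, fix $\Lambda$, and put $h(t)=(1-|t|/a)_+$. The piecewise
linear interpolant of $f$ with nodes in $\Lambda$ is
$(If)(t)=\sum_{x\in\Lambda}h(t-x)f(x)$. We define
\begin{equation}
Q_g(c)=\sum_k c_k\,(If)(k)
=\sum_{k,l}\sum_{x\in\Lambda}c_kc_l\,h(x-k)\,g(x-l).
\label{Q}
\end{equation}
This is a finite linear combination of values of $g$. Since
$\sum_xh(x-k)=1$ and $\sum_kh(x-k)\le1$, we have
$\sum_k(If)(k)^2\le\sum_xf(x)^2$. Hence, by the Cauchy-Schwarz inequality,
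an estimate
\begin{equation}
Q_g(c)\ge\eta\|c\|^2\qquad\text{for all $c$ and $\Lambda$},
\label{coer}
\end{equation}
with $\eta>0$, implies \eqref{RS} with $A=\eta^2$. In Section~\ref{s:3} we
show that the windows \eqref{blocks} satisfy
\begin{align}
Q_{\varphi_\gamma}(c)&\ge\tfrac13(1-a^2)\,\pi^2\gamma^2e^{-\pi\gamma}\,\|c\|^2,
&&\gamma\ge1,\label{key1}\\
Q_{\psi_T}(c)&\ge(1-a^2)\,\hat\psi_T(\oh)\,\|c\|^2,&&T>1.\label{key2}
\end{align}

We now deduce Theorem~\ref{main} from these two inequalities. Let $ab<1$.
The Fourier transform of $e^{-\pi\gamma t^2}$ is
$\gamma^{-1/2}e^{-\pi\nu^2/\gamma}$. Therefore $\hat g$ is again of the form
\eqref{mix}. Its mixing density $\gamma^{-3/2}w(1/\gamma)$ satisfies
\eqref{uni} with $1/\gamma_0$ in place of $\gamma_0$. Since $ab<1$, we have
\[
\gamma_0\ge b^2\qquad\text{or}\qquad 1/\gamma_0\ge a^2 .
\]
The systems $(g,a,b)$ and $(\hat g,b,a)$ have the same frame bounds, so we
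may assume that $\gamma_0\ge b^2$. Passing to $(g(\cdot/b),ab,1)$, we may
further assume that $b=1$, $a<1$ and $\gamma_0\ge1$. Finally, some integer
multiple of $a$ lies in $[\oh,1)$, and replacing $a$ by that multiple only
removes terms from \eqref{frame}. Thus we may take $\oh\le a<1$.

By \eqref{mix} and \eqref{uni}, the function $v^{-3/2}w(1/v)$ is integrable
and non-increasing on $(1,\infty)$. It therefore equals $\rho((v,\infty))$
almost everywhere, for a positive measure $\rho$ on $(1,\infty)$.
Substituting $\gamma=1/v$ in the part of \eqref{mix} with $\gamma<1$, we find
\begin{equation}
g=\int_{[1,\infty)}\varphi_\gamma\,d\mu(\gamma)
+\int_{(1,\infty)}\psi_T\,d\rho(T).
\label{dec}
\end{equation}
The same decomposition holds for $Q_g(c)$. The constants in \eqref{key1} and
\eqref{key2} are positive, and at least one of the two measures in
\eqref{dec} is non-zero. Hence \eqref{coer} holds with some $\eta>0$, and
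$(g,a,1)$ is a Gabor frame. The necessity of $ab<1$ was noted in
Section~\ref{s:1}.

\section{Bounding $Q_g$ from below}
\label{s:3}

In this section we prove \eqref{key1} and \eqref{key2}. We keep $\oh\le a<1$
and $\Lambda$ fixed. An integer $k$ lies in a cell
\[
J_k=[k-p_k,k+q_k),\qquad p_k+q_k=a,
\]
between two consecutive points of $\Lambda$. Since $a<1$, the cells $J_k$ are
pairwise disjoint. We need one lemma for short windows and one for smooth
windows.

\begin{lemma}
\label{short}
Let $g$ be even and continuous, non-increasing on $[0,1]$, convex on
$[\oh,1]$, and zero on $[1,\infty)$. Then, with $G=g(\oh)$,
\[
Q_g(c)\ge\oh\min\big\{(1-a)(g(a/2)-G),\ G/8\big\}\,\|c\|^2\ge0 .
\]
\end{lemma}

\begin{proof}
A point $x=k+\delta\in\Lambda$ with $0\le\delta<1$ contributes
\[
\big(h(\delta)c_k+h(1-\delta)c_{k+1}\big)
\big(g(\delta)c_k+g(1-\delta)c_{k+1}\big)
\]
to \eqref{Q}. Put $S(\delta)=g(\delta)-g(1-\delta)$ and
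$\zeta(\delta)=h(\delta)-h(1-\delta)$. Using
$2c_kc_{k+1}\ge-c_k^2-c_{k+1}^2$, we get
\[
2Q_g(c)\ge\sum_k(V_k+W_k)c_k^2,\qquad
V_k=\sum h(\delta)S(\delta),\quad W_k=\sum g(\delta)\zeta(\delta).
\]
The last two sums run over the $x\in\Lambda$ with $\delta=|x-k|<1$.

Fix $k$, and let $p\le q$ be the numbers $p_k,q_k$ in increasing order. The
distances that occur are $p$ and $q$, together with those of $p+a$ and $q+a$
that are less than $1$. We call the latter the outer distances.

We have $V_k=(qS(p)+pS(q))/a$, where $S$ is non-increasing and
$S(p)\ge g(a/2)-G\ge0$. If $q\le\oh$, then $S(q)\ge0$ and $V_k\ge\oh S(p)$.
If $q>\oh$, then $S(q)=-S(1-q)\ge-S(p)$, so that
\begin{equation}
V_k\ge(q-p)S(p)/a,\qquad q-p>1-a.
\label{V}
\end{equation}
In both cases $V_k\ge(1-a)(g(a/2)-G)$. It remains to show that $W_k\ge0$ or
$V_k+W_k\ge G/8$.

Since $(g(\delta)-G)\zeta(\delta)\ge0$, the distances $p$ and $q$ contribute
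at least
\[
G\big(\zeta(p)+\zeta(q)\big)=G\big(1-h(1-p)-h(1-q)\big)\ge0
\]
to $W_k$. By convexity, $g(1-u)\le2uG$ for $0\le u\le\oh$. Hence an outer
distance $1-u$ contributes at least $-2Gu(1-u/a)\ge-Ga/2$. There are four
cases.

If $p\ge1-a$, there is no outer distance, and $W_k\ge0$. If $q<1-a$, there
are two, but $h(1-p)=h(1-q)=0$, so $W_k\ge G(1-a)\ge0$. Otherwise
$p<1-a\le q$, there is one outer distance, and
\[
aW_k\ge G\,(1-q-a^2/2).
\]
This is non-negative if $q\le\oh$. If $q>\oh$, we use \eqref{V} together with
$S(p)\ge G(1-2p)$ and $q-p<1-3p$. This gives
\[
a(V_k+W_k)\ge G\big(1-p-2p(q-p)-a^2/2\big)
\ge G\big(\oh-3p+6p^2\big)\ge G/8. \qedhere
\]
\end{proof}

\begin{lemma}
\label{smooth}
Let $\omega$ be continuous, even and $1$-periodic, with
$0<\omega_0\le\omega\le2\omega_0$ for some constant $\omega_0$. Put
\[
R(t)=\tfrac14(1-2t),\qquad \Omega=\int_0^1R(t)^2\omega(t)\,dt .
\]
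Let $g$ be real, $C^1$ and piecewise $C^2$, with $g''\in L^2(\Rst)$. If
\begin{equation}
D(c):=2\sum_kc_kf(k)-\Omega\|c\|^2-\int_\Rst\frac{f''(t)^2}{\omega(t)}\,dt\ge0,
\label{D}
\end{equation}
then $Q_g(c)\ge\oh(1-a^2)\,\Omega\,\|c\|^2$.
\end{lemma}

\begin{proof}
Let $K_{p,q}$ be the tent function with support $[-p,q]$ and peak value
$pq/(p+q)$ at $0$. The error of linear interpolation is
\[
(If)(k)-f(k)=\int K_{p_k,q_k}(t)f''(k+t)\,dt .
\]
Therefore
\[
2c_k(If)(k)\ge2c_kf(k)-c_k^2\int K_{p_k,q_k}^2\,\omega
-\int_{J_k}\frac{(f'')^2}{\omega}.
\]
The cells $J_k$ are disjoint, and
$K_{p,q}(t)=aK_{p/a,q/a}(t/a)\le aK_{p/a,q/a}(t)$. Hence it suffices to show
that
\begin{equation}
\int K_{p,q}^2\,\omega\le\Omega\qquad\text{when }p+q=1 .
\label{tent}
\end{equation}

By symmetry we may take $p=\oh-\xi$ and $q=\oh+\xi$ with $\xi\ge0$. There is
equality in \eqref{tent} for $\xi=0$. Also
$\int K_{p,q}^2=\frac13(\frac14-\xi^2)^2$. If $\xi^2\ge\frac18$, the
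left-hand side of \eqref{tent} is at most
$2\omega_0/192\le\omega_0/48\le\Omega$.

Now let $\xi^2\le\frac18$. For $0<u<\oh$, let $\Phi_\xi(u)$ be the sum of
$K_{p,q}(t)^2$ over the points $t$ at distance $\oh-u$ from $\Zst$. The
left-hand side of \eqref{tent} equals
$\int_0^{1/2}\Phi_\xi(u)\,\omega(\oh-u)\,du$. We have $\Phi_0(u)=u^2/2$ and
\begin{align*}
\Phi_\xi(u)&=p^2(u+\xi)^2+q^2(u-\xi)_+^2+p^2(\xi-u)_+^2\\
&\le p^2(u+\xi)^2+q^2(u-\xi)^2\\
&=\Phi_0(u)+\xi^2\big(2u^2-4u+\oh+2\xi^2\big)
\le\Phi_0(u)+\xi^2\big(\tfrac34-3u\big).
\end{align*}
Consequently,
\[
\int(\Phi_\xi-\Phi_0)_+\le\tfrac3{32}\xi^2,\qquad
\int(\Phi_\xi-\Phi_0)=-\tfrac13\xi^2(\oh-\xi^2)\le-\tfrac18\xi^2 .
\]
Since $0\le\omega-\omega_0\le\omega_0$, it follows that
$\int K_{p,q}^2\,\omega-\Omega\le\omega_0\xi^2(\frac3{32}-\frac18)\le0$.
\end{proof}

We first treat the narrow Gaussians. Each is split into a short window and a
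smooth window that carries the tails.

\begin{theorem}
\label{narrow}
Inequality \eqref{key1} holds for all $\gamma\ge1$.
\end{theorem}

\begin{proof}
Put $\lambda=2\pi\gamma\ge2\pi$, $\beta=\lambda^2/6$ and
$g(t)=e^{\lambda(1-t^2)/2}=e^{\pi\gamma}\varphi_\gamma(t)$. We must show that
$Q_g(c)\ge\oh(1-a^2)\beta\|c\|^2$. Define
\[
s(t)=\sum_{j\ge0}(-1)^jg(t+j),\qquad\text{so that}\quad g(t)=s(t)+s(t+1).
\]
For $t\ge1$, the derivative
$g^{(4)}(t)=\lambda^2(\lambda^2t^4-6\lambda t^2+3)g(t)$ lies between
$\frac19\lambda^4t^4g(t)$ and $\lambda^4t^4g(t)$. Hence
$g^{(4)}(t+1)/g^{(4)}(t)\le144e^{-3\pi}<1$, and so $s^{(4)}\ge0$ on
$[1,\infty)$. Integrating from infinity, we obtain
\begin{equation}
0\le(-1)^is^{(i)}(t)\le(-1)^ig^{(i)}(t),\qquad t\ge1,\quad 0\le i\le4 .
\label{mono}
\end{equation}
In particular, $m:=-s'(1)\le\lambda$ and $s''(1)\le\lambda^2-\lambda$.

Let $P$ be the $C^1$-function with $P(1-t)=P(t)$ that is given by
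\[
P(t)=s(1)+mt(1-t)\quad(0\le t\le1),\qquad P(t)=s(t)\quad(t\ge1).
\]
Then $E(t)=P(t)+P(t+1)$ is even and equals $g(t)$ for $|t|\ge1$. With
$H(t)=(1-|t|)_+^2(1+2|t|)$ we write
\[
g=g_0+g_1,\qquad g_1=E+\beta H .
\]

We claim that $g_0$ satisfies the hypotheses of Lemma~\ref{short}. It is even
and continuous, and it vanishes on $[1,\infty)$. Put
$\Delta(t)=s'(1+t)-(1-t)s'(1)-ts'(2)$. From $s'(1)+s'(2)=-\lambda$ we get,
for $0\le t\le1$,
\begin{align*}
-g_0'(t)&=\Delta(t)+\lambda t\big(e^{\lambda(1-t^2)/2}-1-\lambda(1-t)\big)\\
&=\Delta(t)+\frac{\lambda^2}{8}\,t(1-t)^2\big(\lambda(1+t)^2-4\big)
+\lambda\sum_{n\ge3}\frac{(\lambda/2)^n}{n!}\,t(1-t^2)^n .
\end{align*}
Each of the three terms is non-negative on $[0,1]$ and non-increasing on
$[\oh,1]$. For the series this is clear. The middle term has a decreasing
logarithmic derivative, whose value at $\oh$ is
$-2+12\lambda/(9\lambda-16)<0$. Finally, $\Delta\ge0$ because $s'$ is
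concave on $[1,2]$, and $\Delta'(t)\le s''(\frac32)-\int_1^2s''\le0$ for
$t\ge\oh$ because $s''$ is non-increasing and convex there. This proves the
claim, and thus $Q_{g_0}(c)\ge0$.

To $g_1$ we apply Lemma~\ref{smooth} with the constant weight
$\omega=48\beta$, for which $\Omega=\beta$. It remains to verify \eqref{D}.
Put $u_k=c_k+c_{k+1}$. The function \eqref{f} belonging to $g_1$ is
$\beta f_H+f_E$, where
\[
f_H(t)=\sum_lc_lH(t-l),\qquad f_E(t)=\sum_lu_lP(t-l).
\]
We have $f_H(k)=c_k$ and $f_H''(k+t)=(c_k-c_{k+1})(12t-6)$ for $0<t<1$. Hence
$\|f_H''\|^2=48\|c\|^2-12\|u\|^2$. Integration and summation by parts give
\[
\int f_H''f_E''=6\sum_ku_k\int_k^{k+1}f_E''
+12\sum_k(c_k-c_{k+1})\big(f_E(k)-f_E(k+1)\big).
\]
Inserting these in \eqref{D}, and using $12\beta=2\lambda^2$, we find
\[
4D(c)=\beta\|u\|^2+2\sum_{k,l}u_ku_lE(k-l)-\sum_ku_k\int_k^{k+1}f_E''
-\frac{\|f_E''\|^2}{2\lambda^2}.
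\]
For real $\theta$ put
\[
N=\sum_lE(l)\cos l\theta,\qquad Y(t)=\sum_lP''(t+l)e^{-il\theta},\qquad
M=-\int_0^1Y(t)\,dt .
\]
With $\rho_n=\int_n^{n+1}s''\ge0$ we have $\sum_{n\ge1}\rho_n=m$ and
\[
M=2\sum_{n\ge1}\rho_n(1-\cos n\theta)\in[0,4\lambda].
\]
By Parseval's theorem, $D(c)\ge0$ will follow once we show that for all
$\theta$
\begin{equation}
\beta+2N+M-\frac1{2\lambda^2}\Big(M^2+\int_0^1|Y(t)+M|^2dt\Big)\ge0 .
\label{symb}
\end{equation}

The integral in \eqref{symb} is the variance of $Y$ on $[0,1]$. The term
$l=0$ of $Y$ is constant. Since $s''$ is non-negative and non-increasing, each
of the terms $l=\pm n$, $n\ge1$, has variance at most
\[
\int_n^{n+1}\big(s''(t)-s''(n+1)\big)^2dt\le\rho_n\big(s''(n)-s''(n+1)\big).
\]
The triangle and Cauchy-Schwarz inequalities now bound the variance of $Y$ by
$4m\,s''(1)\le4\lambda^2(\lambda-1)$. Moreover,
$M^2/(2\lambda^2)\le2M/\lambda\le M/2$. Hence the left-hand side of
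\eqref{symb} is at least
\[
\tfrac16\lambda^2-2(\lambda-1)+2N+\oh M=\tfrac16(\lambda-6)^2-4+2N+\oh M .
\]
We have $g(1)=1$ and $\sum_{l\ge2}g(l)<10^{-4}$, so
\[
2N=4\sum_{l\ge1}g(l)\big(\cos l\theta-(-1)^l\big)\ge4(1+\cos\theta)-1 .
\]
By \eqref{mono}, $\rho_1=\lambda+2s'(2)\ge\lambda(1-4g(2))>4$, so
$\oh M\ge4(1-\cos\theta)$. Thus $2N+\oh M\ge7$, and \eqref{symb} follows.
\end{proof}

We turn to the windows $\psi_T$. They are Schwartz functions with
\[
e^{\pi\nu^2}\hat\psi_T(\nu)=\int_0^{T-1}e^{-\pi v\nu^2}dv
=\frac{1-e^{-\pi(T-1)\nu^2}}{\pi\nu^2}.
\]
Hence \eqref{key2} is a special case of the next result.

\begin{theorem}
\label{wide}
Let $g$ be an even Schwartz function with $\hat g>0$. Assume that, for
$\nu>0$, the function $e^{\pi\nu^2}\hat g(\nu)$ is non-increasing and
$\nu^2e^{\pi\nu^2}\hat g(\nu)$ is non-decreasing. Then
$Q_g(c)\ge(1-a^2)\,\hat g(\oh)\,\|c\|^2$.
\end{theorem}

\begin{proof}
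Put $\kappa=\pi/4$, $F(z)=\hat g(z/2)$ and $L(z)=z^2F(z)$, and normalize $g$
so that $F(1)=L(1)=1$. By hypothesis,
\begin{equation}
\begin{aligned}
L(z)&\le e^{\kappa(1-z^2)}\le F(z),&&0\le z\le1,\\
F(z)&\le e^{\kappa(1-z^2)}\le L(z),&&z\ge1 .
\end{aligned}
\label{env}
\end{equation}
In this proof $m$ runs through the odd integers. The functions $e^{\pi imt}$
are orthonormal on $[0,1]$, and $R(t)=\sum_m(\pi m)^{-2}e^{\pi imt}$ there.
For $|u|\le1$ and $0\le t\le1$ let
\[
Y_u(t)=\sum_mL(m+u)e^{\pi imt},\qquad \omega(t)=\frac{\pi^2Y_0(t)}{R(t)} .
\]
Since $\omega(1-t)=\omega(t)$, the $1$-periodic extension of $\omega$ is
even. From \eqref{env} and $|\cos\pi mt|\le|m\cos\pi t|$ we get
\[
\omega(t)=8\pi^2\,\frac{\cos\pi t}{1-2t}\,\big(1+\epsilon(t)\big),\qquad
|\epsilon(t)|\le\sum_{m\ge3}m^3e^{\kappa(1-m^2)}<0.051 .
\]
The quotient $\cos\pi t/(1-2t)$ lies between $1$ and $\pi/2$. Hence
$7.5\pi^2\le\omega\le13.3\pi^2$, and Lemma~\ref{smooth} applies with
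$\omega_0=\frac34\pi^4$. Moreover, $\Omega=\sum_mF(m)\ge2$. It thus suffices
to prove \eqref{D}.

By Poisson's summation formula, the Zak transform of $g$ at $\nu=\oh(1+u)$ is
\[
\sum_lg(t-l)e^{2\pi il\nu}=\sum_mF(m+u)e^{\pi i(m+u)t}.
\]
Parseval's theorem therefore gives
$D(c)=\int_0^1|\sum_lc_le^{-2\pi il\nu}|^2\,\Theta(2\nu-1)\,d\nu$, where
\[
\Theta(u)=2\sum_mF(m+u)-\Omega-\pi^4\int_0^1\frac{|Y_u|^2}{\omega}.
\]
The function $\Theta$ is even, so we take $0\le u\le1$. By the choice of
$\omega$,
\[
\pi^4\int_0^1\frac{|Y_u|^2}{\omega}
=\pi^4\int_0^1\frac{|Y_u-Y_0|^2}{\omega}+2\sum_m\frac{L(m+u)}{m^2}-\Omega .
\]
Since $\pi^4/\omega\le\ft$, we arrive at
\begin{equation}
\Theta(u)\ge2\sum_mF(m+u)\Big(1-\frac{(m+u)^2}{m^2}\Big)
-\ft\sum_m\big(L(m+u)-L(m)\big)^2 .
\label{Theta}
\end{equation}

We first consider the terms with $|m|\ge3$. In the first sum, the indices
$\pm m$, $m\ge3$, together give
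\[
\frac{u}{m^2}\big((2m-u)F(m-u)-(2m+u)F(m+u)\big).
\]
This is non-negative, because $F(m-u)\ge e^{\pi mu}F(m+u)$. For the second
sum, the hypothesis gives $-2\kappa z\le L'(z)/L(z)\le2/z-2\kappa z$. With
\eqref{env} it follows that
\[
|L'(z)|\le U(z):=2\kappa z^3e^{\kappa(1-z^2)},\qquad z\ge2 .
\]
The function $U$ decreases on $[2,\infty)$, so
$|L(m\pm u)-L(m)|\le u\int_{m-1}^mU$ for $m\ge3$. Also
$\int_2^\infty U=(4+1/\kappa)e^{-3\kappa}<0.51$. Hence the terms with
$|m|\ge3$ contribute to \eqref{Theta} at least
\begin{equation}
-\ft\cdot2\cdot(0.51)^2u^2\ge-0.7u^2 .
\label{t3}
\end{equation}

Next let $m=-1$, and put $\sigma=1-(1-u)^2\in[0,1]$. The contribution to
\eqref{Theta} is $\chi(x)$, where
\[
x=F(1-u),\qquad \chi(x)=2\sigma x-\ft\big((1-\sigma)x-1\big)^2 .
\]
Let $x_0=e^{\kappa\sigma}$. By \eqref{env}, $(1-\sigma)x\le x_0\le x$, and so
$(1-\sigma)(x+x_0)\le(2-\sigma)e^\sigma\le2+\sigma$. Therefore
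\[
\chi(x)-\chi(x_0)
=(x-x_0)\Big(2\sigma-\ft(1-\sigma)\big((1-\sigma)(x+x_0)-2\big)\Big)\ge0 .
\]
Furthermore, $x_0\ge1+\kappa\sigma+\oh\kappa^2\sigma^2$ and
$0\le1-(1-\sigma)x_0\le\sigma(1-\kappa+\kappa\sigma)\le\sigma$. It follows that
\begin{equation}
\chi(x)\ge2\sigma+\sigma^2\Big(2\kappa+\kappa^2\sigma-\ft(1-\kappa+\kappa\sigma)\Big)
\ge2\sigma+0.85\sigma^2,
\label{tm}
\end{equation}
since the bracket is smallest at $\sigma=1$.

Finally let $m=1$, and put $\tau=(1+u)^2-1$ and $y=1-e^{-\kappa\tau}$. By
\eqref{env}, $F(1+u)\le1-y$ and
\[
1-y\le L(1+u)\le(1+\tau)e^{-\kappa\tau}\le1+y,
\]
where the last step uses $e^{\kappa\tau}\ge1+\oh\tau$. So the contribution to
\eqref{Theta} is at least $-2\tau+2\tau y-\ft y^2$. Now $y$ is a concave
function of $u\in[0,1]$, with $y(0)=0$ and $y(1)>0.9$. Hence $y\ge0.9u$. Also
$y+0.9u\le(\kappa+0.45)\tau\le\frac32\tau$. Replacing $y$ by $0.9u$ thus does
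not increase $2\tau y-\ft y^2$, and the contribution is at least
\begin{equation}
-2\tau+u^2(2.52+1.8u).
\label{tp}
\end{equation}

We add \eqref{t3}--\eqref{tp}. Since $\sigma=u(2-u)$ and
$2\sigma-2\tau=-4u^2$, the result is
\[
\Theta(u)\ge u^2\big(1.22-1.6u+0.85u^2\big).
\]
The quadratic factor has negative discriminant, so $\Theta\ge0$. This proves
\eqref{D}.
\end{proof}

\remark Condition \eqref{uni} enters only through the decomposition
\eqref{dec}. For example, if $\mu$ in \eqref{mix} is an arbitrary measure on
$[\gamma_1,\gamma_2]$, the argument of Section~\ref{s:2} gives a frame
whenever $ab<1$ and either $b^2\le\gamma_1$ or $a^2\le1/\gamma_2$. We do not
know whether Theorem~\ref{main} remains true without \eqref{uni}.

\section{Superconvex windows}
\label{s:4}

In this section we prove Theorem~\ref{super}. The role of the windows
\eqref{blocks} is now played by
\[
g_r(t)=(r-|t|)_++(r-1-|t|)_+,\qquad r>0 .
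\]
For $r\le1$ they are covered by Lemma~\ref{short}.

\begin{lemma}
\label{long}
For $\oh\le a<1$ and $r>1$ we have $Q_{g_r}(c)\ge\oh(1-a)\|c\|^2$.
\end{lemma}

\begin{proof}
The form $Q_{g_r}$ is bounded on $\ell^2(\Zst)$, and the finitely supported
sequences with sum zero are dense. So we may assume that $\sum_lc_l=0$. The
step function $d(t)=-\sum_{l\le t}c_l$ then has compact support. With $f$ as
in \eqref{f}, we have $f'=4(d-\tilde d)$, where
\[
\tilde d(t)=\tfrac14\big(d(t+r)+d(t+r-1)+d(t-r+1)+d(t-r)\big).
\]
The function $\tilde d$ is the mean of two translates of
$\oh(d(t)+d(t-1))$. Hence, by the parallelogram law,
\[
\|\tilde d\|^2\le\|d\|^2-\tfrac14\|c\|^2 .
\]

Let $\Pi$ be the orthogonal projection of $L^2(\Rst)$ that averages a
function between consecutive points of $\Lambda$. In $J_k$ the function $d$
jumps only at $k$, by $-c_k$, and on the remaining cells it is constant. Thus
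\[
\|\Pi d\|^2=\|d\|^2-\sum_k\frac{p_kq_k}{a}\,c_k^2
\ge\|d\|^2-\frac a4\|c\|^2 .
\]
Since $(If)'=\Pi f'$, integration by parts gives
\[
Q_{g_r}(c)=\langle d,\Pi f'\rangle
=4\|\Pi d\|^2-4\langle\Pi d,\tilde d\,\rangle
\ge2\|\Pi d\|^2-2\|\tilde d\|^2\ge\oh(1-a)\|c\|^2 . \qedhere
\]
\end{proof}

Now let $g$ be as in \eqref{sc}. By dilation we may take $b=1$. If
$g(a/2)=0$, the continuous function $\sum_ng(t-na)^2$ vanishes at $t=a/2$,
and $(g,a,1)$ is not a frame. The necessity of $a<1$ was noted in
Section~\ref{s:1}.

Conversely, let $a<1$ and $g(a/2)>0$. If $g(\oh)=0$, the integer translates
of $g$ do not overlap, and \eqref{RS} holds with $A=g(a/2)^2$. Suppose that
$g(\oh)>0$. As in Section~\ref{s:2}, we may replace $a$ by a multiple in
$[\oh,1)$. The convex function $s$ tends to zero at infinity, so
$s(t)=\int(r-t)_+\,d\rho(r)$ with the positive measure $\rho=s''$ on
$(0,\infty)$. Therefore
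\[
g=\int_{(0,\infty)}g_r\,d\rho(r),\qquad \rho\big((\oh,\infty)\big)>0 .
\]
By Lemmas~\ref{short} and \ref{long}, all the forms $Q_{g_r}$ are
non-negative, and those with $r>\oh$ have positive lower bounds independent
of $\Lambda$. Integration yields \eqref{coer}, so $(g,a,1)$ is a Gabor frame.

For the last assertion of the theorem, let $-g'$ be non-negative and convex.
Then $g(t)-g(t+1/b)$ is non-negative and convex on $[0,\infty)$. The same is
therefore true of
\[
s(t)=\sum_{j\ge0}\big(g(t+2j/b)-g(t+(2j+1)/b)\big).
\]
This series converges uniformly, $s\le g$, and \eqref{sc} holds.

\section{Examples of unimodal mixtures}
\label{s:5}

It remains to prove Corollary~\ref{cor}. By Theorem~\ref{main} and the
Fourier invariance of its hypothesis, it suffices to check that $g(\sqrt x)$
or $\hat g(\sqrt x)$ is the Laplace transform of a finite unimodal measure on
$[0,\infty)$. In each case both $g$ and $\hat g$ are integrable, so the
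measure has no atom at $0$ and satisfies the condition in \eqref{mix}.

For (a) and (b) we use Yamazato's theorem \cite{Yam78} that self-decomposable
laws are unimodal. These laws include the point masses, the gamma laws and the
positive stable laws. They form a class closed under dilation, convolution
and weak limits. Now $\exp(-x^{\alpha/2})$ is the Laplace transform of a
positive stable law, or of a point mass if $\alpha=2$, and $(1+x)^{-\alpha}$
is that of a gamma law. Together with
\[
(\cosh\sqrt x)^{-\alpha}
=\prod_{j\ge1}\Big(1+\frac{4x}{(2j-1)^2\pi^2}\Big)^{-\alpha},
\]
this gives (a). By Schoenberg's factorization \cite{Sch51}, an even
integrable totally positive function satisfies
\begin{equation}
\hat g(\sqrt x)=Ce^{-\delta_0x}\prod_{j\ge1}(1+\delta_jx)^{-1},\qquad
C>0,\quad\delta_j\ge0,\quad\sum_j\delta_j<\infty,
\label{PF}
\end{equation}
which gives (b).

For (c) we use the theorem of Kwa\'snicki and Simon \cite{KS22}. It states
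that, for a bell-shaped $g$ and real $\xi\neq0$, the transform
$\hat g(\xi/2\pi)$ equals
\[
\exp\Big(-C_0\xi^2-iC_1\xi+C_2+\int_\Rst\Big[\frac1{i\xi+r}
-\Big(\frac1r-\frac{i\xi}{r^2}\Big)1_{\{|r|\ge1\}}\Big]\phi(r)\,dr\Big).
\]
Here $C_0\ge0$, the constants $C_1,C_2$ are real, $r\phi(r)\ge0$,
$\int_{|r|\ge1}|\phi(r)|\,|r|^{-3}dr<\infty$, and $\phi-k$ changes sign at
most once for every integer $k$.

Let $g$ be even and integrable. By Stieltjes inversion, $g$ determines $\phi$
almost everywhere, so $\phi$ is odd and $C_1=0$. Let $r_1\le r_2\le\ldots$ be
the points, possibly infinite, at which $\phi$ passes the levels
$1,2,\ldots$\,. We have $r_1>0$ because $\hat g$ is bounded. On $(0,\infty)$
write
\[
\phi=\sum_{k\ge1}1_{(r_k,\infty)}+\phi_1,\qquad0\le\phi_1\le1 .
\]
Accordingly $\hat g(\sqrt x)$ splits into two factors. The first has the form
\eqref{PF}, so it is the Laplace transform of a point mass or of a
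log-concave density. The second, which comes from $\phi_1$, is a bounded
Stieltjes function, see \cite{SSV12}, Chs.~6--7. It is thus the Laplace
transform of a finite measure consisting of a possible atom at $0$ and a
non-increasing density. By Ibragimov's theorem \cite{Ibr56}, convolution with
a log-concave density preserves unimodality. This gives (c).

\remark An integrable totally positive function decays exponentially, and the
reciprocal of its Fourier transform is an entire function of Schoenberg's
form. In particular, if the transform decays like a power, the exponent is an
integer. It follows that neither $g$ nor $\hat g$ is totally positive for the
windows $\exp(-|t|^\alpha)$ and $(1+t^2)^{-\alpha}$ of Corollary~\ref{cor}
when $\alpha$ is not an integer.

\end{document}
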